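# Phase retrieval by alternating projections: a constant number of masks, and a random start

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems about the Gerchberg–Saxton algorithm. First, a constant number of random coded diffraction patterns, independent of the dimension $n$, suffices to recover a fixed delocalized signal exactly, stably and in nearly linear time. Previous guarantees for efficient recovery from i.i.d. masks required at least order $\log n$ patterns. Second, with $O(n)$ complex Gaussian measurements the algorithm converges to the signal from almost every starting point, which proves a conjecture of Waldspurger. The same holds, for all signals simultaneously, with $O(\log n)$ Gaussian masks. That order is optimal for uniform stable recovery, and it also suffices for PhaseMax.

## 1. Introduction

Phase retrieval asks for $x_*\in\mathbb C^n$, up to a global phase, given $|Ax_*|$. PhaseMax [1, 2] solves it by convex programming, without lifting, from $O(n)$ measurements. Its guarantees need independent random rows and an anchor vector correlated with the signal. In practice one records a few masked Fourier transforms. One also runs the Gerchberg–Saxton algorithm [3], often from a random point. We give a theorem for each of these two practices.

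### Setting

For vectors of measurements, $\operatorname{avg}$ is the average over coordinates, and
$$\langle y,z\rangle=\operatorname{avg}\bar yz,\qquad \|z\|_p=(\operatorname{avg}|z|^p)^{1/p},\qquad\|z\|=\|z\|_2 .$$
Products and moduli are entrywise. For signals, $|x|_p$ is the usual $\ell_p$ norm. The letters $G,G'$ denote independent standard complex Gaussians.

Let $A\in\mathbb C^{m\times n}$ be injective, with range $V$, and let $P$ be the orthogonal projection onto $V$. Put $g=Ax_*\neq0$. We observe $b=|g|+e\ge0$, where $e$ is arbitrary noise. The Gerchberg–Saxton iteration is
$$z_{t+1}=Tz_t:=P(b\operatorname{ph}z_t),\qquad x_t=A^\dagger z_t,$$
where $\operatorname{ph}z=z/|z|$ and $\operatorname{ph}0=1$. Write $\operatorname{dist}(z,g)=\min_{|\zeta|=1}\|z-\zeta g\|$. Let $\theta(z)\in[0,\pi/2]$ be the angle between $z$ and the line $\mathbb Cg$.

For *coded diffraction patterns*, $m=Ln$ and
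$$Ax=(FD_1x,\dots,FD_Lx),\qquad D_l=\operatorname{diag}(d_l).$$
Here $F$ is any $n\times n$ matrix with unimodular entries and $F^*F=nI$, such as a discrete Fourier transform in any number of variables. We have
$$\langle Ax,Ax'\rangle=\sum_j\omega_j\bar x_jx'_j,\qquad \omega_j=\frac1L\sum_l|d_l(j)|^2. \tag{1}$$
In particular, for the Fourier transform one iteration costs $O(Ln\log n)$ operations.

### Previous results

*Masks.* Candès, Li and Soltanolkotabi [4] proved that PhaseLift recovers a fixed signal from $O(\log^4n)$ random masks, and asked for the optimal number. Gross, Krahmer and Kueng [5] obtained $O(\log^2n)$. Huang and Li [6] obtained $O(\log n)$, which is optimal for masks with erasures, and left uniform recovery of all signals open.

With $O(\log n)$ masks, Cai, Jin, Wu and Xia [7] proved stability up to a factor $\log^2n$, and a benign landscape after overparametrizing to rank $O(\log^5n)$. Exact recovery in the signal dimension is known with $O(\log^4n)$ masks [8]; see also [9]. In experiments about six masks suffice [9].

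Specially designed masks allow algebraic reconstructions [10, 11]. For one or two oversampled random masks, uniqueness and local convergence are known, without dimension-free bounds on the basin or the rate [12].

*Random starts.* For complex Gaussian $A$ and $m\ge Cn$, Waldspurger [13] proved convergence from a spectral initializer. She conjectured that a random isotropic start also succeeds when $m\geq Cn$, and proved a version of this for $m\ge Cn^2$. Zhang [14] reached $m\ge n^{3/2}\operatorname{polylog}n$.

### New results

Call $x$ *$\mu$-flat* if $|x|_4\le\mu n^{-1/4}|x|_2$. This holds whenever $|x|_\infty\le\mu^2n^{-1/2}|x|_2$. All but a vanishing fraction of the unit sphere is $2$-flat.

Call the masks *$K$-regular* if their entries are i.i.d. copies of a variable $d$ with
$$\mathbb Ed=\mathbb Ed^2=0,\qquad\mathbb E|d|^2=1,\qquad K^{-1}\le|d|\le K.$$
Examples are uniform random phases, uniform entries in $\{\pm1,\pm i\}$, and the standard octanary masks of [4].

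We use a variant of the null initializer [12]. Put
$$\varphi(s)=(1-50s)_+,\qquad p=\mathbb E\varphi(|G|),\qquad Q(z)=\operatorname{avg}\varphi(b/\|b\|)|z|^2 .$$
A *spectral start* is a unit vector $z_0\in V$ at which $Q$ is within $p/2500$ of its minimum on the unit sphere of $V$. The power method finds one, with high probability, in $O(\log n)$ iterations.

**Theorem 1 (a constant number of masks).** *There is an absolute $c_0>0$ with the following property. For all $\mu,K$ there are $L_0$ and $c>0$ such that the following holds for $L\ge L_0$ and $n\ge n_0(\mu,K,L)$. Fix a $\mu$-flat signal and draw $L$ masks that are $K$-regular. With probability at least $1-e^{-n^c}$, for all noise with $\|e\|_\infty\le c_0\|g\|$ and every spectral start,*
$$\operatorname{dist}(z_t,g)\le0.96^t\|g\|+25\|e\|\qquad(t\ge1). \tag{2}$$

By (1), the error of $x_t$ is at most $K$ times this bound. So $O(n)$ noiseless Fourier measurements give relative accuracy $\epsilon$ in time $O(n\log n\log(n/\epsilon))$. Some hypothesis on the signal is necessary, since phase masks give the same data for all coordinate vectors.

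**Theorem 2 (almost every start).** *Let $n\ge2$, and consider either model:*

- **(G)** *$A$ has i.i.d. standard complex Gaussian entries and $m\ge Cn$.*
- **(M)** *$A$ consists of $L\ge C\log n$ coded diffraction patterns with i.i.d. standard complex Gaussian mask entries.*

*With probability at least $1-Ce^{-cm}$ in (G), or $1-Ce^{-cL}$ in (M), we have $\frac12|x|_2\le\|Ax\|\le2|x|_2$ for all $x$, and the following hold simultaneously for all $x_*\ne0$ and all noise with $\|e\|\le c\|g\|$.*

1. *For almost every $z_0\in V$, the iterates converge to a point $z$ with $\operatorname{dist}(z,g)\le25\|e\|$.*
2. *Every local minimizer of $\||z|-b\|$ on $V$ obeys the same bound.*
3. *If $\|e\|_\infty\le c_0\|g\|$, then (2) holds for every spectral start.*
4. *If $e=0$ and $\hat x\neq0$ satisfies $|\hat x^*x_*|\ge\tau|\hat x|_2|x_*|_2$, then the PhaseMax program $\max\{\operatorname{Re}\hat x^*x:|Ax|\le b\}$ has a unique solution, equal to $x_*$ up to phase.*

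*The constants are absolute for parts 1–3, and depend on $\tau>0$ for part 4.*

Part 1 in model (G), with $e=0$, proves Waldspurger's conjecture. Model (M) settles the uniform recovery question for Gaussian masks.

The order $\log n$ is necessary for stable recovery of all signals, whatever the masks and the algorithm. Indeed, the $n$ normalized columns of $A$ are orthogonal, while their moduli lie on the unit sphere of an $L$-dimensional real space. By volume comparison, two of these moduli are within $2/(n^{1/L}-1)$ of each other.

Our constants are large. We do not bound the number of iterations in Theorem 2(1), and we do not claim convergence from a random start with a constant number of masks.

## 2. Local convergence from decorrelation

Let $\mathcal F$ be the class of functions $f:\mathbb C^2\to\mathbb R$ such that $f(u,0)=0$, $\mathbb Ef(G,w)=0$ for every $w$, and
$$|f(u,w)-f(u,w')|\le(|w|+|w'|)|w-w'|,\qquad |f(u,w)-f(u',w)|\le|w|^2|u-u'|.$$
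Then $|f(u,w)|\le|w|^2$. The dilates $f_t(u,w)=t^{-2}f(u,tw)$ also lie in $\mathcal F$, and
$$|f_t-f_{t'}|\le4|w|^2|\log(t/t')|. \tag{3}$$

**Lemma 3.** *There are absolute $c_0,r_0>0$ and functions $f^1,f^2\in\mathcal F$, positively homogeneous of degree two in $w$ on $|w|\le r_0$, with the following property. Suppose that $|\|g\|-1|\le c_0$, that $\operatorname{avg}\varphi(|g|)\le2p$, and that*
$$|\operatorname{avg}f^i(g,w)|\le c_0\|w\|^2\qquad(i=1,2;\ w\in V,\ w\perp g,\ \|w\|\le1). \tag{4}$$

(i) *If $\|e\|\le c_0\|g\|$ and $\sin\theta(z_0)\le1/10$, then (2) holds.*

(ii) *If $\|e\|_\infty\le c_0\|g\|$, then every spectral start has $\sin\theta(z_0)\le1/10$.*

*Proof.* (i) For $\zeta\neq0,-1$ put $k(\zeta)=|\operatorname{ph}(1+\zeta)-1|^2/|\zeta|^2\le4$, and put $k(-1)=4$. We first show that $k$ has mean at most $7/8$ on every circle $|\zeta|=r$.

This mean is $2(1-I(r))/r^2$, where $I(r)$ is the mean of $\operatorname{Re}\operatorname{ph}(1+\zeta)$. The function $I$ is continuous, and it is the derivative at $a=1$ of the mean of $|a+\zeta|$. Put $a_j=\binom{1/2}{j}^2$. By Parseval's identity for $(1+\zeta)^{1/2}$, the mean of $|1+\zeta|$ is $\sum a_jr^{2j}$ when $r\le1$. Scaling and differentiating gives
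$$1-I(r)=\sum_{j\ge1}(2j-1)a_jr^{2j}\quad(r<1),\qquad I(r)=\sum_{j\ge1}2ja_jr^{1-2j}\quad(r>1).$$
So the mean of $k$ increases on $(0,1]$. For $r\ge1$ it is at most $2r^{-2}-r^{-3}-r^{-5}/8\le7/8$.

The function $k$ is continuous away from $-1$. Moreover $k(re^{i\vartheta})$ tends uniformly to $\sin^2\vartheta$ as $r\to0$, and to $0$ as $r\to\infty$. Hence $k$ has a smooth majorant $\kappa$ on $\mathbb C\setminus\{0\}$, with circle means at most $0.89$, that is independent of $r$ for small and for large $r$. In particular $|\nabla\kappa(\zeta)|\le C/|\zeta|$.

Choose a radial Lipschitz function $\chi:\mathbb C\to[0,1]$ that vanishes near $0$ and satisfies $4\mathbb E(1-\chi(G))\le0.01$. Set
$$h(u,w)=|w|^2\big[\chi(u)\kappa(w/u)+4(1-\chi(u))\big].$$
Then $\mathbb Eh(G,w)\le0.9|w|^2$. Also $h(u,w)\ge\big||u|\operatorname{ph}(u+w)-u\big|^2$, whichever unit value is given to $\operatorname{ph}0$. A small absolute multiple $f^1$ of $h-\mathbb Eh(G,\cdot)$ lies in $\mathcal F$ and has the stated homogeneity. For small $c_0$, (4) gives
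$$\big\||g|\operatorname{ph}(g+w)-g\big\|\le0.95\|w\|.$$

If $\sin\theta(z)\le1/10$, write $z=\lambda(g+w)$ with $w\perp g$ and $\|w\|=\|g\|\tan\theta(z)$. Since $P$ is a contraction that fixes $g$,
$$\|g\|\sin\theta(Tz)\le\operatorname{dist}(Tz,g)\le0.96\|g\|\sin\theta(z)+\|e\|.$$
For $c_0\le0.004$ this inequality can be iterated, and it gives (2).

(ii) Put $a=1/50$ and $f^2(u,w)=a(\varphi(|u|)-p)|w|^2$. Coordinatewise, $\varphi(b/\|b\|)=\varphi(|g|)+O(c_0)$, and the left side vanishes unless $|g|\le a+O(c_0)$. So for small $c_0$,
$$Q(w)\ge\tfrac34p\|w\|^2\quad(w\perp g),\qquad Q(g/\|g\|)\le3a^2p.$$
A spectral start therefore has $Q(z_0)\le4a^2p$. Since $\sqrt Q$ is a seminorm, the component $w$ of $z_0$ orthogonal to $g$ satisfies $\frac{\sqrt3}2\|w\|\le(2+\sqrt3)a$. Hence $\|w\|<1/10$. ∎

## 3. A constant number of masks

In this section $x_*$ is a $\mu$-flat unit vector and the masks are $K$-regular. Constants may depend on $\mu$ and $K$, and $o(1)$ refers to $n\to\infty$. For $w\in\mathbb C^{Ln}$, $w_l$ is the block belonging to mask $l$.

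**Proposition 4.** *For every $\eta>0$ there are $L_0$ and $c>0$ such that the following holds for each $L\ge L_0$, all sufficiently large $n$, and each $f\in\mathcal F$. With probability at least $1-e^{-n^c}$, every unit $w\in V$ with $w\perp g$ satisfies $|\operatorname{avg}f(g,w)|\le\eta$.*

The difficulty is that, for bounded $L$, vectors of $V$ can concentrate on very few frequencies. We split the peaks of $w$ into a part of low complexity, which $g$ cannot correlate with, and a remainder. Remainders from different masks turn out to be nearly orthogonal, so on average they are small.

### 3.1 Two concentration estimates

We use two standard tools.

*Normal approximation.* Consider a sum $\sum_jd_j\alpha_j$ with $\alpha_j\in\mathbb C^2$, $\sum|\alpha_j|^2\le2$ and $\max|\alpha_j|=o(1)$. By Lindeberg's theorem, it is within $o(1)$ in Wasserstein distance $W_1$ of the circular Gaussian with the same covariance.

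*Concentration.* Let $d$ have independent entries bounded by $K$. Let $\Lambda$ be an affine map into arrays with entries in $\mathbb C^2$. Assume that $\|\Lambda d\|\le2K$ on the polydisc $|d|_\infty\le K$, and that $\|\Lambda d-\Lambda d'\|\le\lambda|d-d'|_2$. If the $\psi_i$ are $1$-Lipschitz, then $X=\operatorname{avg}_i\psi_i((\Lambda d)_i)$ satisfies
$$\mathbb P(|X-\mathbb EX|>t)\le Ce^{-ct^4/\lambda^2}\qquad(0<t\le1). \tag{5}$$
To see this, mollify each $\psi_i$ at scale $t/4$, so that its Hessian is bounded by $C/t$. Then $X+(C/t)\|\Lambda d\|^2$ and $(C/t)\|\Lambda d\|^2$ are convex and $O(\lambda/t)$-Lipschitz on the polydisc. Apply Talagrand's subgaussian concentration inequality for convex Lipschitz functions [15] to each.

**Lemma 5.** *Let $\psi:\mathbb C^2\to\mathbb R$ be $1$-Lipschitz, with $\mathbb E\psi(G,w)=0$ for all $w$. If $0<\eta<1$, $L\ge L_1(\eta)$ and $n$ is large, then with probability at least $1-e^{-n}$,*
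$$|\operatorname{avg}\psi(g,A\delta)|\le\eta+K|x_*^*\delta|\qquad\text{for all }|\delta|_2\le1.$$

*Proof.* By the Lipschitz property it suffices to treat $\delta\perp x_*$. Fix such a $\delta$ and a small $\sigma>0$. Let $S$ be the set of indices where $x_*$ or $\delta$ exceeds $(\sigma n)^{-1/2}$ in modulus. Then $|S|\le2\sigma n$, so Hölder's inequality gives
$$\rho:=|(x_*)_S|_2\le\mu(2\sigma)^{1/4}.$$

Condition on the mask entries indexed by $S$. Each coordinate of $(g,A\delta)$ is a fixed pair plus an asymptotically Gaussian pair. In the Gaussian pair, the first variance is $1-\rho^2$. The covariance has modulus at most $\rho$, because $\delta\perp x_*$. So this pair is within $C\sqrt\rho$ in $W_1$ of a pair $(G,W)$ with independent components. The fixed part of $g$ has norm at most $K\rho$.

Thus the conditional mean of $\operatorname{avg}\psi(g,A\delta)$ has modulus at most $C\sqrt\rho+o(1)$. This is below $\eta/3$ for small $\sigma$.

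Now apply (5) with $\lambda^2=2/(\sigma nL)$. A deviation of $\eta/3$ has probability at most $Ce^{-c\eta^4\sigma nL}$. For large $L$ we may take a union bound over an $\eta/(3K)$-net of the unit ball of $x_*^\perp$, which has size $(C/\eta)^{2n}$. ∎

**Lemma 6.** *Fix $f\in\mathcal F$, a mask $l$, $R\ge1$, and $y\in\mathbb C^n$ with $\|y\|\le1$ and $\|y\|_\infty\le R$. With probability at least $1-Ce^{-cn/R^{16}}$,*
$$|\operatorname{avg}f(g_l,y)|\le C/R+o(1)\|y\|^2,$$
*where the $o(1)$ is uniform in $f,y,R$.*

*Proof.* Since $|x_*|_\infty\le\mu n^{-1/4}$, normal approximation shows that the expectation is $o(1)\|y\|^2$. Delete the entries of $x_*$ larger than $R^2/\sqrt n$. By flatness they have $\ell_2$ norm at most $\mu^2/R^2$. Since $\||y|^2\|\le R$, the average changes by at most $K\mu^2/R$. Now apply (5) with $\psi_i=f(\cdot,y_i)/R^2$, $\lambda=R^2/\sqrt n$ and $t=R^{-3}$. ∎

### 3.2 Peaked vectors

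For a block $y\in\mathbb C^n$ put $\hat y=n^{-1}F^*y$. Then $|\hat y|_2=\|y\|$, $|\hat y|_\infty\le\|y\|_1$ and $\langle Fu,y\rangle=u^*\hat y$. Define
$$\|y\|_{(s)}=\max_{|S|\le s}|\hat y_S|_2,\qquad\mathcal B_H=\{y:\|y\|\le1,\ \|y\|_1\le1/H\}.$$
The seminorm $\|\cdot\|_{(s)}$ is zero if $s<1$.

The next lemma combines Maurey's empirical method, familiar in this context from [16], with an energy increment argument.

**Lemma 7.** *Let $H\ge2$ and $s\ge1$, and let $Y\subset\mathcal B_H$ be closed and convex with $0\in Y$. There is a set $\mathcal N\subset Y$ with*
$$\log|\mathcal N|\le C\big(sH^{-3/5}+H^{1/5}\big)\log(2+nH/s)$$
*such that for every $y\in Y$ some $y^\circ\in\mathcal N$ satisfies*
$$\|y-y^\circ\|_{(s)}\le H^{-1/10},\qquad\operatorname{Re}\langle y^\circ,y-y^\circ\rangle\ge0.$$

*Proof.* Put $\alpha=H^{-1/10}$. An $s$-sparse unit vector $u$ is a convex combination of the $4n$ vectors that have a single nonzero entry, lying in $\sqrt{2s}\{\pm1,\pm i\}$. Let $u'$ be the mean of $M$ independent samples from this combination. Each entry of $F(u-u')$ is a mean of $M$ independent centered variables bounded by $2\sqrt{2s}$. So some realization has $\|F(u-u')\|_4\le C\sqrt{s/M}$.

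On $\mathcal B_H$ we have $\|v\|_{4/3}\le(\|v\|_1\|v\|)^{1/2}\le H^{-1/2}$. Taking $M=\lceil C'sH^{-4/5}\rceil$ therefore gives
$$|\langle F(u-u'),v\rangle|\le\alpha/8\qquad(v\in\mathcal B_H). \tag{6}$$
There are at most $\binom{4n+M}{M}\le(e+4en/M)^M$ possible vectors $u'$.

Given $y$, we construct closed convex sets $Y_t\ni y$, starting from $Y_0=Y$. Let $y_t$ be the point of least norm in $Y_t$. If $\|y-y_t\|_{(s)}\le\alpha$, stop. Otherwise choose an $s$-sparse unit $u$ with $\operatorname{Re}\langle Fu,y-y_t\rangle>\alpha$, and put
$$Y_{t+1}=\{v\in Y_t:\operatorname{Re}\langle Fu',v-y_t\rangle\ge3\alpha/4\}.$$
By (6), $y\in Y_{t+1}$ and $\operatorname{Re}\langle Fu,y_{t+1}-y_t\rangle\ge\alpha/2$.

Minimality gives $\operatorname{Re}\langle y_t,v-y_t\rangle\ge0$ for all $v\in Y_t$. Hence $\|y_{t+1}\|^2\ge\|y_t\|^2+\alpha^2/4$, and the process stops within $4H^{1/5}$ steps. Its last point $y^\circ$ has both required properties. It is determined by the list of vectors $u'$ used, and counting these lists gives the bound on $|\mathcal N|$. ∎

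The next proof sorts Fourier coefficients by size, as in [17].

**Lemma 8.** *Fix $q\ge2$ and put $s_H=nH^{-q}$. Let $H_*(q)\le H\le\sqrt n$, where $H_*(q)$ and $n$ are sufficiently large, and let $l\ne l'$. With probability at least $1-\exp(-n^{1/(q+2)})$, all $y,y'\in\mathcal B_H$ satisfy*
$$|(D_l^*\hat y)^*(D_{l'}^*\hat y')|\le H^{-1/20}+C\|y\|_{(s_H)}.$$

*Proof.* The variables $\xi_j=d_l(j)\overline{d_{l'}(j)}$ are independent, centered and bounded. Put $p_j=|\hat y_j|^2+|\hat y'_j|^2$, so that $\sum p_j\le2$ and $p_j\le2/H^2$.

Choose a Lipschitz function $\chi\ge0$, supported in $[1/2,2]$, with $\sum_{s\in2^{\mathbb Z}}\chi(sx)=1$ for $x>0$. The inner product equals $\sum_sZ_s$, where
$$Z_s(y,y')=\sum_j\xi_j\,\chi(sp_j)\,\overline{\hat y_j}\,\hat y'_j .$$
The sum $Z_s$ has fewer than $4s$ nonzero terms, each of modulus at most $C/s$. Three ranges of $s$ need no randomness.

- For $s\le H^2/4$, $Z_s=0$.
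- The levels $s>nH$ involve only indices with $p_j\le2/(nH)$. They contribute at most $C/H$ in total.
- The levels $H^2/4<s<s_H$ involve fewer than $4s_H$ indices altogether. By Cauchy–Schwarz they contribute at most $C\|y\|_{(s_H)}$.

There remain $O(q\log H)$ levels, each with
$$s\ge\max(H^2/4,s_H)\ge n^{2/(q+2)}/4.$$
For such an $s$, Lemma 7 with $Y=\mathcal B_H$ gives a set $\mathcal N$ with $\log|\mathcal N|\le CqsH^{-3/5}\log H$. For a fixed pair $y,y'$, Hoeffding's inequality gives
$$\mathbb P(|Z_s|>H^{-1/10})\le4\exp(-csH^{-1/5}).$$
For large $H$, a union bound yields $|Z_s|\le H^{-1/10}$ on $\mathcal N\times\mathcal N$, except with probability $4\exp(-c's^{9/10})$.

Each term of $Z_s$ is a $Cs^{-1/2}$-Lipschitz function of $(\hat y_j,\hat y_j')$. When two pairs are compared, fewer than $8s$ terms matter. By Cauchy–Schwarz,
$$|Z_s(y,y')-Z_s(y^\circ,y'^\circ)|\le C\big(\|y-y^\circ\|_{(s)}+\|y'-y'^\circ\|_{(s)}\big)\le2CH^{-1/10}.$$
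The remaining levels thus contribute $O(qH^{-1/10}\log H)$, which proves the lemma. ∎

### 3.3 Proof of Proposition 4

After replacing $f$ by a dilate and $\eta$ by $\eta/K^4$, it suffices to treat $\|w\|=K^{-2}$. Then $w=A\delta$ with $|\delta|_2\le1/K$, and $\|w_l\|\le1$ for every $l$.

We choose, in this order, a large integer $J$, a large number $h$, and a large $L_0$. Put $q=2^{J+5}$ and $h_k=h^{2^k}$ for $k\ge0$.

**The good event.** For each $H=h_k\le\sqrt n$, put
$$R=H^{2^{J-1}},\qquad Y_H=\mathcal B_H\cap\{\|y\|_\infty\le R\}.$$
If $s_H\ge1$, let $\mathcal N_H$ be given by Lemma 7 for $Y_H$ and $s_H$. Otherwise let $\mathcal N_H=\{0\}$, which has the same two approximation properties.

When $s_H\ge1$ and $h$ is large, we have
$$\log|\mathcal N_H|\le Hs_H=nH^{1-q},\qquad n/R^{16}=nH^{-q/4}\ge n^{3/4}.$$
So Lemma 6 and a union bound give
$$|\operatorname{avg}f(g_l,y)|\le C/H+o(1)\|y\|^2\qquad\text{for all }l,\ H,\ y\in\mathcal N_H. \tag{7}$$
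We also require the conclusion of Lemma 8 for all these $H$ and all $l\neq l'$.

For $0\le a<J$, let $\chi_a:\mathbb C\to[0,1]$ be a Lipschitz cutoff that equals $1$ on $|w|\le h_a$ and $0$ on $|w|\ge h_{a+1}$. The functions $f(u,w)\chi_a(w)$ have Lipschitz constants bounded in terms of $h$ and $J$.

By flatness and Hoeffding's inequality, $\sum_j(\omega_j-1)^2|x_{*j}|^2\le C/L$ outside an event of exponentially small probability. By (1), $w\perp g$ then implies $|x_*^*\delta|\le C/\sqrt L$. So for large $L$, Lemma 5 gives
$$|\operatorname{avg}f(g,w)\chi_a(w)|\le\eta/2\qquad\text{for all }a\text{ and all such }w. \tag{8}$$
These events hold together with probability at least $1-e^{-n^c}$. The rest of the proof is deterministic.

**Decomposition.** Sort the coordinates of $w$ with $|w|>h_0$ into shells $h_k<|w|\le h_{k+1}$. For some $a\in\{0,\dots,J-1\}$, the restriction $w^{\rm gap}$ of $w$ to the shells $k\equiv a\pmod J$ has $\|w^{\rm gap}\|^2\le1/J$.

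The other coordinates form the bulk $|w|\le R_{-1}:=h_a$ and the bands $H_r<|w|\le R_r$ for $r\ge0$, where
$$H_r=h_{a+1+Jr}=R_{r-1}^2,\qquad R_r=H_r^{2^{J-1}}.$$
Bands with $H_r>\sqrt n$ are empty, and we omit them. The restriction $w_{lr}$ of $w_l$ to band $r$ lies in $Y_{H_r}$. So we can write $w_{lr}=y_{lr}+v_{lr}$ with
$$y_{lr}\in\mathcal N_{H_r},\qquad\|v_{lr}\|_{(s_{H_r})}\le H_r^{-1/10},\qquad\operatorname{Re}\langle y_{lr},v_{lr}\rangle\ge0.$$
It follows that
$$\|y_{lr}\|^2+\|v_{lr}\|^2\le\|w_{lr}\|^2,\qquad\|v_{lr}\|^2\le\operatorname{Re}\langle w_{lr},v_{lr}\rangle. \tag{9}$$

**The remainders are small on average.** Write $\beta$ for any quantity bounded by $C\sum_r(r+1)H_r^{-1/20}$. This bound tends to $0$ as $h\to\infty$, uniformly in $n$ and $L$.

Both $w_{lr}$ and $v_{lr}$ have $L^1$ norm at most $2/H_r$ and supremum norm at most $2R_r$. Their inner products with the corresponding vectors of an earlier band, or with the bulk, are therefore at most $4R_{r-1}/H_r=4H_r^{-1/2}$. Put $v_l=\sum_rv_{lr}$. By (9), $\|v_l\|^2\le1+\beta\le2$, and
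$$\sum_r\|v_{lr}\|^2\le\operatorname{Re}\langle w_l,v_l\rangle+\beta+\sqrt2\,\|w_l^{\rm gap}\|. \tag{10}$$

The same estimates show that every tail $\sum_{r'\ge r}v_{lr'}$ lies in $4\mathcal B_{H_r}$. For $l\ne l'$, expand $(D_l^*\hat v_l)^*(D_{l'}^*\hat v_{l'})$ and group the terms by the smaller band index $r$. Each group consists of two pairings, each between a remainder from band $r$ and a tail in $4\mathcal B_{H_r}$. By Lemma 8, each pairing is at most $CH_r^{-1/20}$. The whole inner product is therefore at most $\beta$.

Since $\langle w_l,v_l\rangle=\delta^*D_l^*\hat v_l$, we obtain
$$\frac1L\sum_l\operatorname{Re}\langle w_l,v_l\rangle\le\Big|\frac1L\sum_lD_l^*\hat v_l\Big|_2\le\sqrt{2K^2/L+\beta}.$$
Averaging (10) over $l$ gives
$$\Delta:=\frac1L\sum_{l,r}\|v_{lr}\|^2\le\sqrt{2K^2/L+\beta}+\beta+\sqrt{2/J}.$$

**Conclusion.** By (9) and the definition of $\mathcal F$,
$$|\operatorname{avg}f(g_l,w_{lr})-\operatorname{avg}f(g_l,y_{lr})|\le2\|w_{lr}\|\|v_{lr}\|.$$
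By (7) and Cauchy–Schwarz, the bands contribute at most $\beta+o(1)+2\sqrt\Delta$ to $|\operatorname{avg}f(g,w)|$. What is covered neither by the bands nor by (8) is supported on the gap shells, and contributes at most $1/J$. Hence
$$|\operatorname{avg}f(g,w)|\le\eta/2+1/J+\beta+2\sqrt\Delta+o(1).$$
This is at most $\eta$ once $J$, $h$, $L$ and $n$ are large. ∎

### 3.4 Proof of Theorem 1

We check the hypotheses of Lemma 3. The bound on $\|g\|$ follows from (1) and Hoeffding's inequality. The bound on $\operatorname{avg}\varphi(|g|)$ follows from normal approximation and (5) with $\lambda=\mu n^{-1/4}$.

For (4), we must bound $\operatorname{avg}f^i_t(g,w)$ for unit $w\perp g$ and $0<t\le1$. Since $\|w\|_\infty\le\sqrt m$, this quantity does not depend on $t$ for $t\le r_0/\sqrt m$. By (3), it then suffices to apply Proposition 4, with $\eta=c_0/2$, at $O(\log m)$ values of $t$. ∎

## 4. Gaussian masks behave like a Gaussian matrix

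Let $\gamma_k$ be the standard Gaussian measure on $\mathbb C^k$. Call $V$ *$\varepsilon$-Gaussian* if, for every orthonormal family $v_1,\dots,v_k\in V$ with $k\le3$, the empirical law of the $m$ rows of $(v_1,\dots,v_k)$ is within $\varepsilon$ of $\gamma_k$ in the Wasserstein distance $W_2$.

**Proposition 9.** *For every $\varepsilon>0$ there are $C,c$ such that, in both models of Theorem 2 and with the stated probabilities, $V$ is $\varepsilon$-Gaussian and $|\|Ax\|-|x|_2|\le\varepsilon|x|_2$ for all $x$.*

For randomized Hadamard transforms, Cherapanamjeri and Nelson [18] proved a uniform law for Lipschitz test functions with $O(\log^5n)$ masks. We keep their idea of exposing large coordinates first. We replace their union bounds by an entropy inequality and a sequential coupling in the style of Marton and Talagrand.

*Proof.* It suffices to show, with a smaller $\varepsilon$, that the empirical law of $AX$ is within $\varepsilon$ of $\gamma_k$ whenever $X\in\mathbb C^{n\times k}$ and $X^*X=I$. The case $k=1$ then gives the norm estimate, and every orthonormal family in $V$ is within $O(\varepsilon)$ of some such $AX$.

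Convergence in $W_2$ is weak convergence together with convergence of second moments. So it suffices to treat finitely many functions $\psi$, each $1$-Lipschitz or equal to $\pm|u|^2$. For some $\eta=\eta(\varepsilon)>0$, we must exclude
$$\sup_X\operatorname{avg}\psi(AX)\ge\int\psi\,d\gamma_k+\eta.$$

Outside an event of the permitted probability, $\|Ax\|\le3|x|_2$ for all $x$. This is the usual singular value bound in (G), and it follows from (1) and a chi-square bound in (M). On that event, $X\mapsto\operatorname{avg}\psi(AX)$ is Lipschitz in Frobenius norm on $\{X^*X\preceq I\}$, with an absolute constant.

In model (G), the rows of $AX$ are i.i.d. with law $\gamma_k$. Bernstein's inequality and a net of size $(C/\eta)^{6n}$ finish the proof.

Now consider model (M). Fix a small $\kappa=\kappa(\eta)$. By shrinking and rounding $X$, we may restrict to matrices with $(1-\kappa)I\preceq X^*X\preceq I$ whose rows lie in a fixed set of size $(Cn/\kappa)^6$. Let $E$ be the event that one of these matrices has $\operatorname{avg}\psi(AX)\ge\int\psi\,d\gamma_k+\eta/2$. Assume $\mathbb P(E)>0$. **Condition on $E$**, and let $X$ be the first such matrix in a fixed ordering. All expectations below are conditional on $E$.

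*Entropy.* List the rows of $X$ as $X_{\pi_1},\dots,X_{\pi_n}$, so that $\rho_s=|X_{\pi_s}|_2^2$ is nonincreasing. Then $\rho_1\le1$ and $\sum\rho_s\le3$. The label $\lambda_s=(\pi_s,X_{\pi_s})$ takes at most $N=n(Cn/\kappa)^6$ values. Let $u_s=(d_l(\pi_s))_{l\le L}\in\mathbb C^L$.

Reveal $\lambda_1,u_1,\lambda_2,u_2,\dots$ in this order. Let $p_s$ be the conditional probability of $\lambda_s$ given everything revealed before it. Let $q_s$ be the corresponding conditional density of $u_s$ with respect to $\gamma_L$. Both are evaluated at the realized values.

For any fixed label sequence, the selected mask vectors are independent Gaussians before conditioning on $E$. So the joint density of the first $s$ labels and vectors is at most $1/\mathbb P(E)$:
$$\sum_{r\le s}\log(p_rq_r)\le\log\frac1{\mathbb P(E)}\qquad\text{almost surely, for every }s.$$
Multiply by $\rho_s-\rho_{s+1}\ge0$, where $\rho_{n+1}=0$, and sum over $s$. This gives
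$$\sum_s\rho_s\log q_s\le\log\frac1{\mathbb P(E)}+3\max_s\log\frac1{p_s}.$$
Since $\mathbb E(1/p_s)\le N$, Jensen's inequality yields
$$\mathbb E\sum_s\rho_s\log q_s\le\log\frac1{\mathbb P(E)}+3\log(nN). \tag{11}$$

*Coupling.* Talagrand's transport inequality [19] states that $W_2^2(\nu,\gamma_L)\le\mathrm{KL}(\nu\,\|\,\gamma_L)$ in the complex normalization. Apply it to the conditional law of $u_s$, using fresh auxiliary randomness for each $s$.

We obtain vectors $\xi_s$ such that, given the past and $\lambda_s$, the vector $\xi_s$ has law $\gamma_L$, and the conditional mean of $|u_s-\xi_s|_2^2$ is at most that of $\log q_s$. The weight $\rho_s$ is determined by $\lambda_s$. So the right side of (11) also bounds $\mathbb E\sum_s\rho_s|u_s-\xi_s|_2^2$.

Row $(l,i)$ of $AX$ is $\sum_sF_{i\pi_s}u_s(l)X_{\pi_s}$. Define $\Gamma$ by replacing each $u_s$ with $\xi_s$, and then adding to each row a fresh Gaussian vector with conditional covariance $I-X^*X$.

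Each row of $\Gamma$ is the sum of conditionally centered Gaussian increments whose conditional covariances add up to $I$. By the exponential martingale for its characteristic function, it has law exactly $\gamma_k$. Since the columns of $F$ are orthogonal,
$$\mathbb E\|AX-\Gamma\|^2\le\frac2L\Big(\log\frac1{\mathbb P(E)}+3\log(nN)\Big)+6\kappa.$$

On the other hand, $\mathbb E\operatorname{avg}(\psi(AX)-\psi(\Gamma))\ge\eta/2$, so the left side is at least some $c(\eta)>0$. For small $\kappa$ we conclude that $\log(1/\mathbb P(E))\ge cL-C\log n$. ∎

## 5. Convergence from almost every start

Normalize $\|g\|=1$, and suppose that $V$ is $\varepsilon$-Gaussian. For a unit $w\in V$ with $w\perp g$, couple $(g,w)$ with $(G,G')$. This gives $|\operatorname{avg}f(g,w)|\le4\varepsilon$ for every $f\in\mathcal F$. Since $\mathcal F$ is closed under dilation, the hypotheses of Lemma 3 hold for every signal when $\varepsilon$ is small. This proves Theorem 2(3).

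We use the following *limit principle*. Take a sequence of instances with $\varepsilon\to0$ and $\|e\|\to0$. Take bounded tuples of vectors in $V$, of fixed length, each spanning at most three dimensions. Along a subsequence their Gram matrices converge, and their empirical laws converge in $W_2$ to the corresponding circular Gaussian. Averages then converge for every function of quadratic growth that is almost surely continuous under the limit law. If $g$ is in the tuple, $b$ may be included, with limit $|G|$.

### 5.1 Geometry

The population dynamics in part (a) below was studied in [13, 14]. Testing curvature in the direction of the signal, as in part (b), goes back to [20]. Second-order conditions for the amplitude loss also appear in [21].

**Lemma 10.** *Suppose that $V$ is $\varepsilon$-Gaussian and $\|e\|\le\varepsilon$.*

(a) *For $\tau>0$ and $\varepsilon\le\varepsilon(\tau)$, every orbit with $\cos\theta(z_0)\ge\tau$ reaches the set $\sin\theta\le1/10$.*

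*There is also an absolute $\tau_0>0$ such that the following hold for small $\varepsilon$.*

(b) *Every unit $z\in V$ with $\cos\theta(z)\le\tau_0$ has $\operatorname{avg}(b|g|^2/|z|)>2\|b\|$, where $0/0=0$.*

(c) *If $z,w\in V$, $z\ne0$ and $b\operatorname{Im}(\bar zw)\equiv0$, then $w\in\mathbb Rz$.*

*Proof.* (a) After changing the phase of $g$, write a unit vector as $z=\alpha g+\beta v$, with $\alpha,\beta\ge0$ and $v\perp g$ a unit vector. Put $\Psi(\alpha,\beta)=\mathbb E|G||\alpha G+\beta G'|$.

Apply the limit principle to $\operatorname{Re}\langle w,Tz\rangle=\operatorname{avg}\operatorname{Re}(\bar wb\operatorname{ph}z)$ for arbitrary unit $w\in V$. In the limit, the component of $w$ orthogonal to $g$ and $v$ is independent of them and contributes nothing. Using conjugation symmetry as well, we obtain
$$\|Tz-\Psi_\alpha g-\Psi_\beta v\|\to0\qquad\text{uniformly as }\varepsilon\to0,$$
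where subscripts denote partial derivatives.

The function $\Psi$ is homogeneous of degree one. On the unit circle it is given by the classical formula for correlated Rayleigh variables:
$$\Psi=h(\alpha^2),\qquad h(\rho)=\frac\pi4\sum_{j\ge0}\binom{1/2}{j}^2\rho^j .$$
Put $k(\rho)=h(\rho)-2\rho h'(\rho)$. Then $\Psi_\beta=\beta k$ and $\Psi_\alpha=\alpha(k+2h')$, evaluated at $\rho=\alpha^2$.

The series gives $k\le\pi/4$ and $2h'\ge\pi/8$. Also $k\ge0$, since $\Psi$ is even and convex in $\beta$. Thus $\Psi_\beta/\Psi_\alpha\le\frac23\beta/\alpha$ and $\Psi_\alpha\ge\pi\alpha/8$. For small $\varepsilon$, it follows that $\tan\theta(Tz)\le\frac34\tan\theta(z)$ whenever $\alpha\ge\tau$ and $\beta\ge1/10$.

(b) Otherwise take counterexamples with $\varepsilon,\tau_0\to0$. Then $(g,z)$ converges in law to $(G,G')$, and $\|b\|\to1$. By lower semicontinuity,
$$2\ge\mathbb E|G|^3\,\mathbb E|G'|^{-1}=\frac{3\sqrt\pi}4\cdot\sqrt\pi=\frac{3\pi}4,$$
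which is false.

(c) In a counterexample we may assume that $z,w$ are unit vectors with $\operatorname{Re}\langle z,w\rangle=0$. Apply the limit principle to $\min(b,1)|\operatorname{Im}(\bar zw)|$. It gives jointly circular Gaussians $Z,W$ of unit variance such that $\operatorname{Im}(\bar ZW)=0$ almost surely and $\zeta=\mathbb E\bar ZW$ is purely imaginary. But Wick's formula gives $\mathbb E(\operatorname{Im}\bar ZW)^2=(1+3|\zeta|^2)/2>0$. ∎

### 5.2 Avoiding saddles and singularities

The map $T$ is discontinuous, so the usual theorems on saddle avoidance [22] do not apply directly. We show that $T$ expands volume near its discontinuities, and that this prevents almost every orbit from converging to one.

**Proposition 11.** *Let $V$ be any subspace and $b\ge0$ any vector with property (c) of Lemma 10. For almost every $z_0\in V$, the iterates converge to a fixed point $z\ne0$ of $T$ such that*
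$$\operatorname{avg}(b|w|^2/|z|)\le2\|w\|^2\qquad\text{for all }w\in V. \tag{12}$$

*Proof.* Constants in this proof may depend on $V$ and $b$.

**Step 1: every orbit converges.** This is the standard Łojasiewicz argument; compare [23]. On the torus of phase vectors, consider the real-analytic function $\mathcal E(u)=\frac12\|P(bu)\|^2$. Put $u_t=\operatorname{ph}z_t$ and $s_t=\|z_{t+1}-z_t\|$. Since $\operatorname{Re}\langle z_t,b(u_t-u_{t-1})\rangle\ge0$,
$$\mathcal E(u_t)-\mathcal E(u_{t-1})\ge s_t^2/2.$$
The gradient of $\mathcal E$ at $u_t$ is a fixed multiple of $b\operatorname{Im}(\bar u_tz_{t+1})=b\operatorname{Im}(\bar u_t(z_{t+1}-z_t))$. So its norm is at most $Cs_t$.

Let $r_t=\lim_j\mathcal E(u_j)-\mathcal E(u_t)$. If some $r_t$ vanishes, the orbit is eventually constant. Otherwise, Łojasiewicz's gradient inequality on the compact torus gives $r_t^{1-a}\le Cs_t$ for some $a\in(0,1)$ and all large $t$. By concavity, $r_t^a-r_{t+1}^a\ge cs_{t+1}^2/s_t$. Therefore
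$$2s_{t+1}\le s_t+C(r_t^a-r_{t+1}^a),$$
and $\sum s_t<\infty$.

**Step 2: the normalized map is injective.** Let $I$ be the set of coordinates $i$ with $b_i>0$ that do not vanish identically on $V$. Other coordinates do not affect $T$. Let $\Omega=\{z\in V:z_i\ne0\text{ for all }i\in I\}$, an open set of full measure.

On $\Omega$, $T$ is the gradient of the convex function $\Phi(z)=\operatorname{avg}b|z|$, for the real inner product $\operatorname{Re}\langle\cdot,\cdot\rangle$. Its Hessian satisfies
$$\mathsf H_z(w,w)=\operatorname{avg}\frac{b\,(\operatorname{Im}\bar zw)^2}{|z|^3},\qquad\mathsf H_z(w,w)+\mathsf H_z(iw,iw)=\operatorname{avg}\frac{b|w|^2}{|z|}. \tag{13}$$

Let $S$ be the unit sphere of $V$. Property (c), with $w=iz$, shows that $\Phi>0$ on $S$. Hence on $S$,
$$c\le\Phi(z)=\operatorname{Re}\langle z,Tz\rangle\le\|Tz\|\le\|b\|.$$
Since $T$ is invariant under positive scaling, limits of orbits with $z_0\neq0$ are nonzero, and normalized orbits follow the map $U(z)=Tz/\|Tz\|$.

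We claim that $U$ is injective on $S\cap\Omega$. Suppose $Tz=\lambda Tz'$ with $\lambda>0$. Then
$$\Phi(z)=\lambda\operatorname{Re}\langle z,b\operatorname{ph}z'\rangle\le\lambda\Phi(z).$$
By symmetry $\lambda=1$, so equality holds. Thus $z$ and $z'$ have the same phases on $I$, and (c) gives $z=z'$.

**Step 3: almost no orbit has its limit outside $\Omega$.** Let $z\in S\cap\Omega$, and let $z^\perp$ be its real orthogonal complement. The Hessian annihilates $z$ and preserves $z^\perp$. By (13), property (c) and compactness, its eigenvalues on $z^\perp$ are bounded below by a positive constant.

The derivative of $U$ is $\mathsf H_z/\|Tz\|$ followed by projection onto $U(z)^\perp$. So its Jacobian is
$$\operatorname{Jac}U(z)=\frac{\Phi(z)}{\|Tz\|^{2n}}\det(\mathsf H_z|_{z^\perp})\ge c\,\|\mathsf H_z\|_{\rm op}.$$
In particular $U$ is a local diffeomorphism on $S\cap\Omega$, and preimages of null sets are null. So almost every orbit stays in $\Omega$.

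By the second identity in (13), $\operatorname{Jac}U(z)\to\infty$ as $z$ approaches a point of $S\setminus\Omega$. If an orbit in $\Omega$ converges to such a point, the chain rule gives $\operatorname{Jac}U^t\to\infty$ at its starting point. But injectivity gives
$$\int_S\operatorname{Jac}U^t\le\operatorname{vol}(S)\qquad\text{for every }t.$$
By Fatou's lemma, these starting points form a null set.

**Step 4: almost no orbit converges to a saddle.** A limit $z\in\Omega$ is a fixed point of $T$, and $DU(z/\|z\|)=\mathsf H_z|_{z^\perp}$. Suppose that this map has an eigenvalue greater than $1$.

By the center-stable manifold theorem [24, Theorem III.7], $z/\|z\|$ has an open neighborhood such that all points whose forward orbits stay in it lie in a submanifold of positive codimension. Countably many such neighborhoods cover all fixed points of this kind. Since preimages of null sets are null, almost no orbit converges to any of them.

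So for almost every start the limit satisfies $\mathsf H_z\preceq\mathrm{Id}$, and (13) gives (12). ∎

### 5.3 Proof of Theorem 2

Apply Proposition 9 with a small $\varepsilon$. Part 3 was proved above.

*Part 1.* Let $z$ be a nonzero fixed point satisfying (12). Taking $w=g$ and using $\|z\|\le\|b\|$ gives
$$\operatorname{avg}\frac{b|g|^2}{|z|/\|z\|}\le2\|b\|.$$
By Lemma 10(b), $\cos\theta(z)>\tau_0$. Since $z$ is fixed, Lemma 10(a) gives $\sin\theta(z)\le1/10$. Lemma 3(i) then gives $\operatorname{dist}(z,g)\le25\|e\|$. By Proposition 11, almost every orbit converges to such a point.

*Part 2.* The squared loss is $\|z\|^2-2\Phi(z)+\|b\|^2$. If $z\notin\Omega$, some $w\in V$ satisfies
$$\Phi(z+tw)+\Phi(z-tw)-2\Phi(z)\ge c|t|,$$
so $z$ is not a local minimizer. A local minimizer therefore lies in $\Omega$, and satisfies $Tz=z$ and $\mathsf H_z\preceq\mathrm{Id}$. The argument of part 1 applies to it.

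*Part 4.* Define $y\in V$ by $\langle y,Ax\rangle=\hat x^*x$, and rescale it to unit norm. Since $A$ is nearly isometric, we can choose the phase of $g$ so that $\langle y,g\rangle\ge\tau/2$. The feasible set is compact, so a maximizer $z$ exists. By phase invariance of the feasible set, $\langle y,z\rangle$ is real.

Suppose $z\ne g$, and put $w=(z-g)/\|z-g\|$. Then $\langle y,w\rangle\ge0$, and feasibility gives $\operatorname{Re}(\bar gw)\le0$ in every coordinate.

If this happened for a sequence $\varepsilon\to0$, the limit pair would satisfy $\operatorname{Re}(\bar GW)\le0$ almost surely. This forces $W=\zeta G$ with $|\zeta|=1$ and $\operatorname{Re}\zeta\le0$. Then $\|w-\zeta g\|\to0$, so $\zeta$ is the limit of the nonnegative numbers $\langle y,w\rangle/\langle y,g\rangle$. This is a contradiction. ∎

## References

1. T. Goldstein, C. Studer. PhaseMax: convex phase retrieval via basis pursuit. arXiv:1610.07531.
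2. S. Bahmani, J. Romberg. Phase retrieval meets statistical learning theory: a flexible convex relaxation. AISTATS, 2017.
3. R. Gerchberg, W. Saxton. A practical algorithm for the determination of phase from image and diffraction plane pictures. *Optik* 35, 1972.
4. E. Candès, X. Li, M. Soltanolkotabi. Phase retrieval from coded diffraction patterns. arXiv:1310.3240.
5. D. Gross, F. Krahmer, R. Kueng. Improved recovery guarantees for phase retrieval from coded diffraction patterns. arXiv:1402.6286.
6. G. Huang, S. Li. PhaseLift for coded diffraction patterns: optimal sampling rate. arXiv:2608.02450.
7. J.-F. Cai, Z. Jin, T. Wu, R. Xia. Stable recovery and benign overparameterized landscapes for phase retrieval from coded diffraction patterns. arXiv:2609.30825.
8. E. Candès, X. Li, M. Soltanolkotabi. Phase retrieval via Wirtinger flow: theory and algorithms. arXiv:1407.1065.
9. M. Huang, T. Wang. The Gauss–Newton method for phase retrieval from coded diffraction patterns. arXiv:2610.18021.
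10. E. Candès, Y. Eldar, T. Strohmer, V. Voroninski. Phase retrieval via matrix completion. *SIAM J. Imaging Sci.*, 2013.
11. A. Bandeira, Y. Chen, D. Mixon. Phase retrieval from power spectra of masked signals. *Inf. Inference*, 2014.
12. P. Chen, A. Fannjiang, G.-R. Liu. Phase retrieval with one or two diffraction patterns by alternating projections with the null initialization. *J. Fourier Anal. Appl.*, 2018.
13. I. Waldspurger. Phase retrieval with random Gaussian sensing vectors by alternating projections. arXiv:1609.03088.
14. T. Zhang. Phase retrieval by alternating minimization with random initialization. arXiv:1812.01255.
15. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81, 1995.
16. M. Rudelson, R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.*, 2008.
17. I. Haviv, O. Regev. The restricted isometry property of subsampled Fourier matrices. SODA, 2016.
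18. Y. Cherapanamjeri, J. Nelson. Uniform approximations for randomized Hadamard transforms with applications. arXiv:2203.01599.
19. M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6, 1996.
20. J. Sun, Q. Qu, J. Wright. A geometric analysis of phase retrieval. *Found. Comput. Math.*, 2018.
21. A. McRae. Phase retrieval via overparametrized nonconvex optimization: nonsmooth amplitude loss landscapes. arXiv:2511.19045.
22. J. Lee, M. Simchowitz, M. Jordan, B. Recht. Gradient descent only converges to minimizers. COLT, 2016.
23. D. Noll, A. Rondepierre. On local convergence of the method of alternating projections. *Found. Comput. Math.*, 2016.
24. M. Shub. *Global Stability of Dynamical Systems.* Springer, 1987.
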